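\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\title[Invariant Volumes and H\"older Superrigidity]
{Invariant Volumes and H\"older Superrigidity for Anosov Actions of
Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple Lie group whose simple factors have real rank at
least two. We show that an Anosov action of $G$ preserves a smooth volume
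as soon as one regular Anosov element has no wandering points. Over such an
action, cocycle superrigidity holds in the H\"older category for every
H\"older bundle. Together with a theorem of Damjanovi\'c, Spatzier, Vinhage
and Xu, this shows that the action is algebraic. An example shows that the
recurrence hypothesis cannot be dropped.
\end{abstract}

\maketitle


\section{Introduction}

Let $G$ be a semisimple Lie group whose simple factors have real rank at least
two. Zimmer's superrigidity theorem describes the derivative of a volume
preserving $G$ action, in a measurable framing, by a representation $\pi$ of
$G$ and a compact error. To classify actions one needs this description to be
continuous. Goetze and Spatzier \cite{gs1} obtained a H\"older version for
Anosov actions under two hypotheses: a volume is preserved, and $\pi$ is
multiplicity free. This was the starting point of their classification of
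Cartan actions \cite{gs2}; see also Feres and Labourie \cite{fl}.

The strongest classification known for connected groups is due to
Damjanovi\'c, Spatzier, Vinhage and Xu \cite{dsvx}. It allows multiplicities,
but it assumes an invariant volume and a dense set of Anosov elements in a split
Cartan subgroup. For lattices in simple groups, Lee and Maldonado \cite{lm}
have recently classified the volume preserving actions with a single Anosov
element. Their first step is a continuous form of superrigidity for the
derivative, obtained from the algebra generated by the stable projections.
For lattices, the invariant volume has been dispensed with on nilmanifolds
\cite{brw1} and in certain minimal dimensions \cite{bl}.

In this paper we treat connected groups, on arbitrary closed manifolds, with
one Anosov element and no invariant measure. We assume only that a regular
Anosov element has no wandering points. Theorem \ref{volthm} says that the
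action then preserves a smooth volume. Our main result, Theorem \ref{mainthm},
says that the measurable framing in Zimmer's theorem is then H\"older, modulo
the compact group. This holds for all multiplicities, and for every H\"older
bundle with a $G$ action, with no hyperbolicity or bunching assumption on the
fibers. It yields a Liv\v sic theorem for arbitrary linear cocycles
(Corollary \ref{livcor}), a statement which is false over a single Anosov
diffeomorphism \cite{pw}. It also shows that the action satisfies the
hypotheses of \cite{dsvx}, and so is algebraic (Corollary \ref{classcor}).

One might hope to remove the recurrence hypothesis as well. This is impossible:
Theorem \ref{exthm} gives an Anosov action of
$SL(3,\R)\times SL(3,\R)\times SL(6,\R)$ with no invariant probability measure,
for which all these conclusions about the derivative fail. We do not know
whether such an example exists for a simple group. Nor do we settle the
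question in \cite{lm} of whether Anosov actions of lattices preserve a volume.

To find the volume we perturb the SRB measure to a Gibbs measure. The perturbed
measure is still large along every expanded root subgroup, so the high entropy
method of Einsiedler and Katok \cite{ek} gives it extra invariance, which passes
to one of the two conformal measures from which it is built. The high entropy
method was used to produce invariant measures in \cite{brw2}, and was applied
to Bowen--Margulis--Sullivan measures by Fr\c aczyk and Lee \cite{frl}. For the
superrigidity theorem we show, using unipotent elements of $G$, that every
orbit segment is shadowed by one at whose two ends the measurable framing is
bounded. Shadowing was used in the measurable Liv\v sic problem by Butler
\cite{butler}, for conformal structures. Our passage from shadowing to uniform
growth rates and a dominated splitting draws on ideas of Kalinin and Sadovskaya
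\cite{ks2} and of DeWitt and Gogolev \cite{dg}.

\section{Invariant Volumes}

In this section we fix notation and prove Theorem \ref{volthm}.

\subsection{Preliminaries}
Throughout, $G$ is the group of real points of a connected, simply connected
semisimple algebraic $\R$-group, and every simple factor of $G$ has real rank
at least $2$. Any connected linear semisimple Lie group with this rank
condition is finitely covered by such a group. Let $A$ be a maximal connected
$\R$-split Cartan subgroup and $Z$ its centralizer, which is the product of $A$
and a compact group. We consider a locally free $C^\infty$ action of $G$ on a
closed connected Riemannian manifold $M$, with normalized volume $m$.

The action is \emph{Anosov} if some element of $G$ acts hyperbolically on the
normal bundle of the orbit foliation. That is, this bundle splits continuously
into a uniformly contracted and a uniformly expanded invariant subbundle. This
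includes the actions called Anosov in \cite{gs1}. An \emph{Anosov element} is
an element $a\in A$ which has this property and is regular, meaning that no
root vanishes on $\log a$.

\begin{lem}
Every Anosov action has an Anosov element $a$. For any such element there is an
invariant splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^c$ is tangent to the
$Z$ orbits, $E^s$ is uniformly contracted and $E^u$ is uniformly expanded.
\end{lem}
\begin{proof}
Let $g$ be hyperbolic on the normal bundle. Every element commuting with $g$
preserves the splitting. The derivatives of the powers of the elliptic and
unipotent Jordan components of $g$ grow at most polynomially, so the
$\R$-split component is also hyperbolic. Conjugate it into $A$. All nearby
elements of $A$ are hyperbolic, and we choose a regular one. It acts on the
tangent bundle of the $G$ orbits by $\Ad(a)$. Hence it is isometric on $E^c$ for
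a suitable norm, and hyperbolic on $TM/E^c$. This gives the splitting.
\end{proof}

Fix an Anosov element $a$. Let $N^+$ and $N^-$ be the unipotent subgroups
expanded and contracted by conjugation by $a$, and let $P^\pm=ZN^\pm$. We write
$W^s,W^u,W^{cs},W^{cu}$ for the usual invariant foliations. They are preserved
by $Z$. The orbits of $N^+$ lie in leaves of $W^u$, and those of $N^-$ in leaves
of $W^s$. Let $j(g,x)$ be the logarithm of the Jacobian of $g$ at $x$ with
respect to $m$.

Take small discs $\mathsf U\subset W^u(x)$ and $\mathsf S\subset W^s(x)$, and a
small ball $\mathsf Z$ about the identity of $Z$. Let $[\xi,\eta]$ be the point
$W^s_{loc}(\xi)\cap W^{cu}_{loc}(\eta)$. The map
$(\xi,z,\eta)\mapsto z[\xi,\eta]$ identifies
$\mathsf U\times\mathsf Z\times\mathsf S$ with an open subset of $M$, which we
call a \emph{box}. The sets on which $\xi$ is constant are its
\emph{$cs$-plaques}, and those on which $\eta$ is constant are its
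\emph{$cu$-plaques}. Boxes are always taken relatively compact in larger ones,
so positive continuous densities are bounded above and below on them. We use
the following standard facts \cite{hps,ps,br}.
\begin{enumerate}
\item[(P1)] In a box, $m=\varrho_0\,d\xi\,dz\,d\eta$ with $\varrho_0$ positive
and continuous. The leaf volumes of the plaques are likewise positive, jointly
continuous multiples of $dz\,d\eta$ and $d\xi\,dz$. A change of boxes, or the
action of an element of $Z$, locally transforms $\xi$ and $\eta$ separately by
maps with positive continuous Jacobians, and preserves Haar measure in $z$.
\item[(P2)] Given $\delta>0$, two points in one $cs$-plaque of a sufficiently
small box stay $\delta$-close under all positive real powers of $a$. After
moving one of them by a small element of $Z$, they are exponentially asymptotic.
In particular the oscillation of $j(a^n,\cdot)$ on $cs$-plaques is bounded
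independently of $n\ge0$. The same holds for $cu$-plaques and negative powers.
\item[(P3)] Let $B_n(x,\delta)=\{y: d(a^kx,a^ky)<\delta \text{ for }
0\le k\le n\}$, with $\delta$ small and fixed. There are $c,\gamma>0$,
independent of $x$ and $n$, such that
$m(B_n(x,2\delta))\le c\,m(B_n(x,\delta))$, and such that for each
$y\in B_n(x,\delta)$ there is $z$ in a fixed compact subset of $Z$ with
\[ d(a^kx,a^kzy)\le c\,e^{-\gamma\min(k,n-k)},\qquad 0\le k\le n. \]
\end{enumerate}

\begin{lem}\label{hopflem}
\begin{enumerate}
\item If every point is nonwandering for $a$, then a nonempty closed
$Z$-invariant union of unstable leaves, or of stable leaves, is all of $M$.
\item A $Z$-invariant probability measure of full support which in every box is
equivalent to a product $d\tau^u(\xi)\,dz\,d\tau^s(\eta)$ is ergodic for $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $X$ be such a union of unstable leaves. The union $O$ of the local
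stable manifolds of the points of $X$ is a neighborhood of $X$, and
$d(a^ny,X)\to0$ uniformly for $y\in O$. So the interior points of $O$ outside
$X$ are wandering. There are none, so $X$ is open as well as closed. For stable
leaves use $a^{-1}$.

(2) By Hopf's argument, a $Z$-invariant function is constant along stable and
unstable leaves off a null set. In a box it is therefore almost everywhere
independent of $z$, of $\xi$ and of $\eta$. Now use full support and the
connectedness of $M$.
\end{proof}

\begin{thm}\label{volthm}
Let $a$ be an Anosov element for an action of $G$ on $M$. Then $G$ preserves a
smooth positive density if and only if every point of $M$ is nonwandering
for $a$.
\end{thm}

In particular the second condition does not depend on $a$. When it holds we
call the action \emph{nonwandering}. It holds, for example, if some Anosov
element is topologically transitive.

\subsection{Proof of Theorem \ref{volthm}}
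One direction is Poincar\'e recurrence. Assume that every point is nonwandering
for $a$. For $t\in\R$ let $G$ act on finite measures by
\[ T^t_g\sigma=g_*\big(e^{tj(g,\cdot)}\sigma\big). \]
Note that $T^1_gm=m$. We shall construct eigenmeasures $\sigma^+$ of $P^+$ and
$\sigma^-$ of $P^-$, for the parameters $t$ and $1-t$, and multiply them to get
a $Z$-invariant measure $\nu$. For small $t>0$, extra invariance of $\nu$ will
force $\sigma^-$ to be an eigenmeasure of all of $G$.

Call a measure \emph{$cu$-regular} if in every box it has the form
$\varrho\,d\xi\,dz\,d\tau^s(\eta)$, with $\varrho$ positive and continuous and
$\tau^s$ a measure on $\mathsf S$. Call it \emph{$cs$-regular} if it has the
form $\varrho\,d\tau^u(\xi)\,dz\,d\eta$.

\begin{lem}\label{eigenlem}
For every $t$ there are a $cu$-regular probability measure $\sigma^+$ and a
$cs$-regular probability measure $\sigma^-$, both of full support, and
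homomorphisms $\lambda^\pm:P^\pm\to\R$ vanishing on $N^\pm$, such that
\[ T^t_p\sigma^+=e^{\lambda^+(p)}\sigma^+\quad(p\in P^+),\qquad
T^{1-t}_p\sigma^-=e^{\lambda^-(p)}\sigma^-\quad(p\in P^-). \]
\end{lem}
\begin{proof}
By symmetry it suffices to construct $\sigma^+$. For $p\in P^+$ the elements
$a^{-n}pa^n$, $n\ge0$, are bounded, so $p$ preserves $E^u$. Let $j^u(p,x)$ be
the logarithm of its Jacobian on $E^u$, and put $\varphi=tj-j^u$. This is a
continuous cocycle for $P^+$ which is H\"older in $x$. For $y\in W^u(x)$ set
\[ h(x,y)=\lim_{n\to\infty}\big(\varphi(a^{-n},x)-\varphi(a^{-n},y)\big),
\qquad \omega_x=e^{h(x,\cdot)}\vol_{W^u(x)}. \]
The limit is uniform on local leaves. From the cocycle identity
\[ \varphi(a^{-n},px)=\varphi(a^{-n}pa^n,a^{-n}x)+\varphi(a^{-n},x)
-\varphi(p,x) \]
we get $h(px,py)=h(x,y)+\varphi(p,y)-\varphi(p,x)$ for $p\in P^+$, and
$h(x,ux)=\varphi(u,x)$ for $u\in N^+$. Hence
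\begin{equation}\label{omegaeqn}
T^t_p\omega_x=e^{\varphi(p,x)}\omega_{px}\quad(p\in P^+),\qquad
T^t_u\omega_x=\omega_x\quad(u\in N^+).
\end{equation}

Let $\cK_t$ be the cone of finite measures whose conditional measures on local
unstable leaves are proportional to the $\omega_x$. It is convex, and it is
weakly closed because $\omega_x$ depends continuously on $x$. If $f$ is positive
and continuous, the normalized conditional densities of $T^t_{a^n}(fm)$ converge
uniformly to those of the $\omega_x$. So every limit point of the normalizations
of $T^t_{a^n}(fm)$ lies in $\cK_t$, and $\cK_t\ne\{0\}$. By \eqref{omegaeqn},
$Z$ preserves $\cK_t$ and $N^+$ fixes each of its elements.

Apply the Schauder--Tychonoff theorem successively to finitely many generators
of a dense subgroup of $A$, each time restricting to the subcone of eigenvectors
just found. This gives an eigenvector of $A$ in $\cK_t$. Averaging over the
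compact factor of $Z$ gives an eigenvector $\sigma^+$ of $P^+$.

Any eigenvector $\sigma\in\cK_t$ of $Z$, with eigenvalue $e^{\lambda}$, is
$cu$-regular. Indeed, the eigenvalue equation shows that locally
$\sigma=\int e^{-\lambda(z)}T^t_z\tau\,dz$ for a measure $\tau$ on the
transversal $\bigcup_{\eta\in\mathsf S}W^u_{loc}(\eta)$. Since
$\sigma\in\cK_t$, we have $\tau=\int\omega_\eta\,d\tau^s(\eta)$, and (P1) gives
the claim. Finally, the support of $\sigma$ is $M$ by Lemma \ref{hopflem}(1).
\end{proof}

In a box write $\sigma^+=\varrho_+\,d\xi\,dz\,d\tau^s$ and
$\sigma^-=\varrho_-\,d\tau^u\,dz\,d\eta$, and define
\begin{equation}\label{nueqn}
\nu=\frac{\varrho_+\varrho_-}{\varrho_0}\,d\tau^u(\xi)\,dz\,d\tau^s(\eta).
\end{equation}
This does not depend on the choice of $\tau^u$ and $\tau^s$. Under the coordinate
changes in (P1), the Jacobians in $\xi$ and $\eta$ cancel between numerator and
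denominator. So \eqref{nueqn} defines a finite measure
$\nu=\sigma^+\sigma^-/m$ on $M$ of full support, and the construction commutes
with the action of $Z$. For $z\in Z$ it follows that
\[ z_*\nu=\frac{(T^t_z\sigma^+)(T^{1-t}_z\sigma^-)}{T^1_zm}
=e^{\lambda^+(z)+\lambda^-(z)}\nu. \]
Comparing total masses, we find that $\nu$ is $Z$-invariant and that
\begin{equation}\label{lambdaeqn}
\lambda^++\lambda^-=0\quad\text{on }Z.
\end{equation}
We rescale $\nu$ to have mass one. It is $Z$-ergodic by Lemma \ref{hopflem}(2).

\begin{lem}\label{porouslem}
Let $X\in\mathfrak n^+$ be a nonzero root vector, let $u_r=\exp(rX)$, and let
$q>0$. For all sufficiently small $t>0$, every Borel set $Y$ with
$\nu(Y)\ge q$ contains points $x$ and $u_rx$ with $r\neq0$.
\end{lem}
\begin{proof}
Choose an integer $L>2$ with $2(2/L)^{q/4}\le e^{-1}$. Let $b$ be the positive
real power of $a$ with $bu_rb^{-1}=u_{Lr}$, and put $J=\max|j(b,\cdot)|$. We
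prove the lemma whenever $2tJ<1$.

Suppose that $Y$ contains no such pair. Take a compact $Y'\subset Y$ with
$\nu(Y')\ge q/2$. By compactness, for some $\delta>0$ the $\delta$-neighborhood
$O$ of $Y'$ satisfies
\begin{equation}\label{gapeqn}
u_rO\cap O=\emptyset\quad\text{for }1/L\le|r|\le1.
\end{equation}
Let $F_n$ be the set of $x$ such that $b^kx\in Y'$ for at least $qn/4$ integers
$k\in[0,n)$. Define $F_n'$ in the same way using $O$. Since $\nu$ is
$b$-invariant, $\nu(F_n)\ge q/4$.

We first estimate $\sigma^+(F'_n)$. Fix $x$, and let $I\subset[0,1)$ be an
$L$-adic interval of length $L^{-k}$. By \eqref{gapeqn}, any two $r\in I$ with
$b^ku_rx\in O$ differ by less than $L^{-k-1}$. So these $r$ lie in at most two
of the $L$ subintervals of $I$ of the next generation. Consequently the set of
$r\in[0,1)$ with $b^ku_rx\in O$ at $l$ prescribed times $k$ has length at most
$(2/L)^l$. Summing over the sets of times,
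\[ \big|\{r\in[0,1):u_rx\in F_n'\}\big|\le 2^n(2/L)^{qn/4}\le e^{-n}. \]
The maps $u_r$, $0\le r\le1$, distort $\sigma^+$ by a bounded factor. Integrating
over $x$ therefore gives $\sigma^+(F_n')\le c_1e^{-n}$.

Next cover $M$ by finitely many boxes which are small enough for (P2) to hold
with $\delta$. In each box, the union of the $cu$-plaques meeting $b^nF_n$ is
contained in $b^nF'_n$. On unions of $cu$-plaques, both $\nu$ and $\sigma^+$ are
comparable to $\tau^s$. Hence $\nu(b^nF_n)\le c_2\sigma^+(b^nF_n')$, with $c_2$
independent of $n$.

Finally, taking total masses in $T_b^t\sigma^+=e^{\lambda^+(b)}\sigma^+$ gives
$|\lambda^+(b)|\le tJ$. The same equation then gives
$\sigma^+(bF)\le e^{2tJ}\sigma^+(F)$ for every Borel set $F$. Altogether
\[ q/4\le\nu(F_n)=\nu(b^nF_n)\le c_1c_2\,e^{(2tJ-1)n}, \]
which is false for large $n$.
\end{proof}

The group $N^+$ acts freely, since $a^{-n}ua^n\to1$ for $u\in N^+$ and the action
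is uniformly locally free. Let $\nu_x$ be the leafwise measures of $\nu$ on
$N^+$ \cite[Theorem 6.3]{el}. There is a conull set $M_1$ such that $u$ lies in
the support of $\nu_x$ whenever $u\in N^+$ and $x,ux\in M_1$. Let $S_x$ be the
smallest connected subgroup of $N^+$ which is normalized by $A$ and contains the
support of $\nu_x$. We use the following case of the high entropy theorem
\cite[Theorem 8.5]{ek}. See \cite[Section 4]{brw2} for its formulation for
locally free $G$ actions; it is applied to the $A$-ergodic components, which
have the same leafwise measures.

\begin{thm}[Einsiedler--Katok]\label{ekthm}
Let $\nu$ be an $A$-invariant probability measure with $S_x=N^+$ almost
everywhere. If $X$ and $X'$ are root vectors for two nonproportional positive
roots, then $\nu$ is invariant under the commutator of $\exp X$ and $\exp X'$.
\end{thm}

Choose a basis $X_1,\dots,X_l$ of $\mathfrak n^+$ consisting of root vectors.
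Fix $t\in(0,1/2)$ so small that Lemma \ref{porouslem} holds for every $X_i$
with $q=1/l$. The set $\{x:S_x=N^+\}$ is $Z$-invariant, so it is null or conull.
If it were null, then for some $i$ the set of $x\in M_1$ with
$X_i\notin\operatorname{Lie}(S_x)$ would have measure at least $1/l$. This set
contains no pair $x,\exp(rX_i)x$ with $r\ne0$, contrary to Lemma
\ref{porouslem}. Thus Theorem \ref{ekthm} applies to our $\nu$.

\begin{lem}\label{transferlem}
If $u\in N^+$ is close to the identity and preserves $\nu$, then
$T_u^{1-t}\sigma^-=\sigma^-$.
\end{lem}
\begin{proof}
We work in a box, with test functions supported away from its boundary, so that
$u$ preserves each $cu$-plaque. On the plaque $\eta$ put
\[ m_\eta=\varrho_0\,d\xi\,dz,\qquad \sigma^-_\eta=\varrho_-\,d\tau^u\,dz,
\qquad f=\varrho_+/\varrho_0. \]
Up to the normalization of $\nu$,
\[ m=\int m_\eta\,d\eta,\quad \sigma^+=\int fm_\eta\,d\tau^s,\quad
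\sigma^-=\int\sigma^-_\eta\,d\eta,\quad \nu=\int f\sigma^-_\eta\,d\tau^s. \]
The integrands are weakly continuous in $\eta$, and $d\eta$ and $\tau^s$ have
full support. So the identities $T_u^1m=m$, $T^t_u\sigma^+=\sigma^+$ and
$u_*\nu=\nu$ hold on \emph{every} plaque. The first two give
$f(ux)=e^{(t-1)j(u,x)}f(x)$. The third, $u_*(f\sigma^-_\eta)=f\sigma^-_\eta$,
then becomes $T^{1-t}_u\sigma_\eta^-=\sigma_\eta^-$. Integrate with respect to
$d\eta$.
\end{proof}

Let $Q$ be the stabilizer of the ray through $\sigma^-$ under $T^{1-t}$. It is a
closed subgroup containing $P^-$, hence parabolic. Let $\alpha,\alpha'$ be
adjacent simple roots, and choose root vectors $X,X'$ for them with
$[X,X']\neq0$. By Theorem \ref{ekthm} and Lemma \ref{transferlem}, $Q$ contains
the commutator of $\exp rX$ and $\exp rX'$ for all small $r$. So
$[X,X']\in\operatorname{Lie}(Q)$, and $\alpha$ and $\alpha'$ are both roots of
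$Q$. Since $G$ has no factor of rank one, every simple root has a neighbor.
Therefore $Q=G$.

It follows that $\lambda^-$ extends to a homomorphism $G\to\R$, and so vanishes.
By \eqref{lambdaeqn} we have $\lambda^+(a)=0$, whence
$\int e^{tj(a^n,\cdot)}d\sigma^+=1$ for all $n$. In a box, $\sigma^+$ and $m$ have
comparable projections to the $\xi$ coordinate. By (P2), the integrals
$\int e^{tj(a^n,\cdot)}dm$ are therefore bounded away from zero for $n\ge0$.
Since $t<1/2$, Jensen's inequality gives
\[ \inf_{n\ge0}\int e^{j(a^n,\cdot)/2}\,dm>0. \]
These integrals are matrix coefficients of the unitary representation of $G$ on
$L^2(M,m)$. As $a$ has nontrivial projection to each simple factor, the
Howe--Moore theorem \cite{hm} gives a nonzero $G$-invariant vector. Hence $G$
preserves a probability measure $\mu=fm$ with $f\in L^1(m)$.

It remains to show that $f$ is smooth and positive. For positive continuous $f'$
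we have $\|\mu-a^n_*(f'm)\|\le\|f-f'\|_{L^1}$, and the limit points of
$a^n_*(f'm)$ lie in the closed cone $\cK_0$. So $\mu\in\cK_0$. By the proof of
Lemma \ref{eigenlem}, $\mu$ is $cu$-regular with full support. By symmetry it is
$cs$-regular. Comparing the two expressions for $\mu$ in a box shows that $f$ may
be taken positive and continuous. Now $\log f(gx)=\log f(x)-j(g,x)$ everywhere,
and so
\[ \log f(y)-\log f(x)=\sum_{k\ge0}\big(j(a,a^ky)-j(a,a^kx)\big),\qquad
y\in W^s(x). \]
Thus $f$ is uniformly $C^\infty$ along $W^s$, and likewise along $W^u$ and the
$Z$ orbits. By Journ\'e's lemma \cite{journe}, $f$ is $C^\infty$. \qed

\section{H\"older Superrigidity and Liv\v sic's Theorem}

We now state the main theorem, its consequences, and the example which shows that
its hypothesis is needed. The proofs occupy the remaining subsections.

\subsection{Statement of Results}
A \emph{H\"older $G$-bundle} is a principal or vector bundle over $M$ with
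H\"older transition functions, together with a lift of the $G$ action by bundle
automorphisms. We require the lift to be locally H\"older in $(g,x)$ in local
trivializations. For a nonwandering Anosov action, ``almost everywhere'' refers
to the invariant volume given by Theorem \ref{volthm}.

\begin{thm}\label{mainthm}
Suppose that the action of $G$ on $M$ is Anosov and nonwandering. Let
$H\subset GL(d,\R)$ be a real algebraic group, and let $P\to M$ be a H\"older
principal $G$-bundle with structure group $H$. Then there exist
\begin{enumerate}
\item a continuous homomorphism $\pi:G\to H$,
\item a compact subgroup $K\subset H$ which centralizes $\pi(G)$, and
\item a H\"older section $s:M\to P/K$
\end{enumerate}
such that
\begin{equation}\label{simpleeqn}
s(gx)=g\,s(x)\,\pi(g)^{-1}\quad\text{for all }g\in G\text{ and }x\in M.
\end{equation}
Moreover, given any $\pi$ and $K$ as in (1) and (2), every measurable section of
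$P/K$ which satisfies \eqref{simpleeqn} almost everywhere for each $g$ agrees
almost everywhere with a H\"older section.
\end{thm}

\begin{remark}
Taking for $H$ the algebraic hull of the frame bundle gives the main theorem of
\cite{gs1}, with $K$ compact for all multiplicities and with no volume assumed.
In that case $H$ is the Zariski closure of $\pi(G)K$, so $K$ is normal in $H$.
\end{remark}

\begin{cor}\label{livcor}
For a nonwandering Anosov action, every measurable invariant section of a
H\"older $G$-vector bundle agrees almost everywhere with a H\"older section. In
particular, a measurable conjugacy between two H\"older cocycles
$G\times M\to GL(d,\R)$ agrees almost everywhere with a H\"older conjugacy.
\end{cor}

An action is \emph{bi-homogeneous} if it is the action by left translations on
$K_0\backslash L/\Lambda$ given by a homomorphism $G\to L$. Here $\Lambda$ is a
cocompact lattice in a Lie group $L$, and $K_0$ is a compact subgroup which
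centralizes the image of $G$.

\begin{cor}\label{classcor}
For an Anosov action of $G$ on $M$ the following are equivalent.
\begin{enumerate}
\item The action is nonwandering.
\item The action preserves a smooth positive density.
\item The frame bundle of $M$ has a H\"older section modulo a compact group as in
Theorem \ref{mainthm}.
\item Up to a finite cover, the action is $C^\infty$ conjugate to a
bi-homogeneous action.
\end{enumerate}
When these hold, there are a H\"older Riemannian metric and a H\"older splitting
$TM=\bigoplus E_\chi$, indexed by the weights of $\pi$, with
$\|bv\|=e^{\chi(\log b)}\|v\|$ for all $b\in A$ and $v\in E_\chi$.
\end{cor}

\begin{thm}\label{exthm}
The group $SL(3,\R)\times SL(3,\R)\times SL(6,\R)$ has an Anosov action on a
closed connected manifold which preserves no probability measure. All four
conditions of Corollary \ref{classcor} fail for this action.
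\end{thm}

\subsection{Proof of Theorem \ref{mainthm}}
By Theorem \ref{volthm} we may assume that $m$ is $G$-invariant. It is ergodic
for $G$ by Lemma \ref{hopflem}(2), and hence for $a$ by Moore's theorem
\cite{zimmer}. We use Zimmer's theorem in the form given by Fisher and Margulis
\cite[Theorem 1.3]{fm}. It states that, over an ergodic probability preserving
action of $G$, an integrable cocycle into $H$ is measurably cohomologous to the
product of a continuous homomorphism $\pi$ and a cocycle into a compact group
centralizing $\pi(G)$. In a bounded measurable trivialization of $P$ our cocycle
is bounded on compact subsets of $G$, so the theorem applies. Thus a measurable
solution $s$ of \eqref{simpleeqn} exists, and we need only prove the last
assertion of Theorem \ref{mainthm}. By \cite[Proposition B.5]{zimmer} we may
assume that \eqref{simpleeqn} holds for all $g$ on an invariant conull set, and
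we only evaluate $s$ on this set.

Let $V=\R^d$ and $\cE=P\times_HV$. Choose a $K$-invariant inner product on $V$
for which $\pi(A)$ is symmetric and the corresponding maximal compact subgroup
of $G$ acts orthogonally. A measurable lift of $s$ is a family of isomorphisms
$C(x):V\to\cE_x$ with
\begin{equation}\label{frameeqn}
g\,C(x)=C(gx)\,\pi(g)\,k(g,x),
\end{equation}
where $k(g,x)$ is orthogonal and commutes with $\pi(G)$. We call a H\"older
$G$-vector bundle with such data $(\pi,C)$ a \emph{framed bundle}. Duals, exterior
powers and symmetric powers of framed bundles are framed. The lemmas below apply
to all framed bundles.

To compare different fibers, embed $\cE$ as a H\"older subbundle of some
$M\times\R^D$. Let $\Pi_x$ be the orthogonal projection onto $\cE_x$, and
represent $g:\cE_x\to\cE_{gx}$ by the $D\times D$ matrix $\cA(g,x)=g\circ\Pi_x$.
These matrices satisfy the cocycle identity and are H\"older in $x$. Put
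$|C|(x)=\max(\|C(x)\|,\|C(x)^{-1}\|)$. Let $e^\Lambda=\|\pi(a)\|$ be the largest
eigenvalue of $\pi(a)$, and let $V^{top}$ be its eigenspace.

The main step is to show that $\|\cA(a^n,x)\|$ grows at the rate $\Lambda$ at
every point. We begin with a partial bound for $C$ along unstable leaves.

\begin{lem}\label{leaflem}
There are a conull set $M_0$ and a function $\Psi:M_0\to\R$ such that
$\|C(x)|_{V^{top}}\|\le\Psi(y)$ whenever $x,y\in M_0$ and $x\in W^u_{loc}(y)$.
\end{lem}
\begin{proof}
Choose $R$ with $m\{|C|\le R\}>1/2$. Let $M_0$ be the set of points $y$ whose
backward orbit visits $\{|C|\le R\}$ with frequency greater than $1/2$, and for
which $\log|C|(a^{-k}y)=o(k)$. This set is conull by the ergodic theorem, since
$\log|C|\circ a-\log|C|$ is bounded by \eqref{frameeqn}.

Write $x_k=a^{-k}x$ and $y_k=a^{-k}y$, and define norms on $\R^D$ by
\[ \|w\|_k=\|C(y_k)^{-1}\Pi_{y_k}w\|+\|w-\Pi_{y_k}w\|. \]
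Each is within a factor $2|C|(y_k)$ of the Euclidean norm. By \eqref{frameeqn},
$e^{-\Lambda}\cA(a,y_k)$ has norm at most $1$ from $\|\cdot\|_k$ to
$\|\cdot\|_{k-1}$. The difference $\cA(a,x_k)-\cA(a,y_k)$ is exponentially small
in $k$. So, between the same norms, $e^{-\Lambda}\cA(a,x_k)$ has norm at most
\[ 1+c\,|C|(y_k)\,|C|(y_{k-1})\,e^{-\gamma' k}, \]
where $c,\gamma'>0$ are uniform constants. The product $\Psi_0(y)$ of these
numbers over $k\geq1$ is finite.

Choose $n$ with $|C|(x_n)\le R$ and $|C|(y_n)\le R$. If $v\in V^{top}$ is a unit
vector, then $C(x)v=e^{-n\Lambda}\cA(a^n,x_n)C(x_n)v'$ for another unit vector
$v'$. Hence $\|C(x)v\|\le4R^2|C|(y)\Psi_0(y)$.
\end{proof}

For an isomorphism $C$ from $V$ to a Euclidean space, put
\[ \Phi(C)=|\det C|^{-1}+\sum_{i=1}^d
\big\|{\textstyle\bigwedge^i}C\big|_{(\bigwedge^iV)^{top}}\big\|. \]
The spaces $(\bigwedge^iV)^{top}$ are $P^+$-invariant. So $\Phi(C\pi(p))$ is
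comparable to $\Phi(C)$, uniformly for $p$ in compact subsets of $P^+$. A bound
on $\Phi(C)$ does not bound $C$, but finitely many translates of it do.

\begin{lem}\label{properlem}
There is a finite set $\mathcal N\subset N^-$ with the following property. For
every $R$ there is an $R'$ such that, if $\Phi(C\pi(v)^{-1})\le R$ for all
$v\in\mathcal N$, then $\|C\|,\|C^{-1}\|\le R'$.
\end{lem}
\begin{proof}
Let $\mathcal W$ be a set of representatives of the Weyl group which contains the
identity and acts orthogonally on $V$. Since $N^-P^+$ is open and dense, there is
$g\in G$ with $gw=v_w^{-1}p_w\in N^-P^+$ for every $w\in\mathcal W$. Let
$\mathcal N=\{v_w\}$. Then $\Phi(C\pi(v_w)^{-1})$ is comparable to
$\Phi(C\pi(g)\pi(w))$. By the polar decomposition of $C\pi(g)$, it suffices to
show that the symmetric matrices $\Sigma$ with $\Phi(e^\Sigma\pi(w))\le R$ for
all $w$ form a bounded set.

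Otherwise take an unbounded sequence $\Sigma_n$ of them, with
$\Sigma_n/\|\Sigma_n\|\to\Sigma\ne0$. The determinants of $e^{\Sigma_n}$ are
bounded above and below, so $\tr\Sigma=0$. Let $\omega$ be a unit vector in
$\pi(w)(\bigwedge^iV)^{top}$. The function
$r\mapsto\log\|e^{r\Sigma_n}\omega\|$ is convex, vanishes at $0$, and is at most
$\log R$ at $1$. In the limit we get $\|e^{r\Sigma}\omega\|\le1$ for all $r\ge0$.
So $\omega$ lies in the sum of the nonpositive eigenspaces of $\Sigma$ on
$\bigwedge^iV$. Thus
\begin{equation}\label{slopeeqn}
\langle\Sigma\omega,\omega\rangle\le0,\quad\text{with equality only if }
\Sigma\omega=0.
\end{equation}

Let $e_1,\dots,e_d$ be any orthonormal eigenbasis of $\pi(a)$, with eigenvalues
$e^{\ell_1}\ge\dots\ge e^{\ell_d}$. Applying \eqref{slopeeqn} to
$\pi(w)(e_1\wedge\dots\wedge e_i)$ gives
\[ h_i^w:=\sum_{k\le i}\langle\Sigma\pi(w)e_k,\pi(w)e_k\rangle\le0,\qquad
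h^w_d=0. \]
Since $\sum_w\Ad(w)\log a=0$, summation by parts yields
\[ 0=\sum_w\tr\big(\Sigma\,d\pi(\Ad(w)\log a)\big)
=\sum_w\sum_{i<d}(\ell_i-\ell_{i+1})h_i^w. \]
Hence $h^w_i=0$ whenever $\ell_i>\ell_{i+1}$. Take $w=1$. By \eqref{slopeeqn},
$\Sigma$ annihilates $e_1\wedge\dots\wedge e_i$ for these $i$. Being symmetric,
it preserves each eigenspace of $\pi(a)$, and it has trace zero on each. Now
choose the $e_k$ to diagonalize $\Sigma$, in decreasing order within each
eigenspace of $\pi(a)$. The first nonzero diagonal entry of $\Sigma$ is then
positive, which contradicts $h^1_i\le0$.
\end{proof}

Call a measurable function $f$ on $M$ \emph{$cs$-tight} if for every box and
every $\epsilon>0$ there is an $R$ such that $\{f>R\}$ has relative volume less
than $\epsilon$ in almost every $cs$-plaque of the box. The point is that $R$
does not depend on the plaque. Define \emph{$cu$-tight} similarly.

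\begin{lem}\label{tightlem}
The function $|C|$ is both $cs$-tight and $cu$-tight.
\end{lem}
\begin{proof}
Apply Lemma \ref{leaflem} to the bundles $\bigwedge^i\cE$ and $\bigwedge^d\cE^*$.
It shows that $f(x)=\Phi(C(x))$ is essentially bounded on almost every local
unstable leaf. By \eqref{frameeqn}, a small element of $Z$ changes $f$ by a
bounded factor. So $f$ is essentially bounded on almost every $cu$-plaque. In a
box this means that $f(\xi,z,\eta)\le\Psi(\eta)$ almost everywhere, for a finite
measurable function $\Psi$. By (P1) and Fubini's theorem, $f$ is $cs$-tight.

An element $v\in N^-$ is a diffeomorphism which maps each leaf of $W^{cs}$ to
itself and moves points a bounded distance in the leaf. So $f\circ v$ is also
$cs$-tight. By \eqref{frameeqn}, $f(vx)$ is comparable to
$\Phi(C(x)\pi(v)^{-1})$. Lemma \ref{properlem} now shows that $|C|$ is
$cs$-tight. For the other assertion replace $a$ by $a^{-1}$.
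\end{proof}

\begin{lem}\label{shadowlem}
There is a constant $R$ such that for every $x\in M$ and $n\geq0$ there is a
point $y$ with
\[ d(a^kx,a^ky)\le Re^{-\gamma\min(k,n-k)}\quad(0\le k\le n),\qquad
R^{-1}\le e^{-n\Lambda}\|\cA(a^n,y)\|\le R. \]
\end{lem}
\begin{proof}
Fix $\delta$ as in (P3). Cover $M$ by $l$ boxes which are small enough for (P2)
to hold with this $\delta$. Given $\epsilon$, choose $R_0$ by Lemma
\ref{tightlem} for all these boxes. In each box, the union of the $cs$-plaques
meeting $B_n(x,\delta)$ lies in $B_n(x,2\delta)$. By (P1),
\[ m\big(B_n(x,\delta)\cap\{|C|>R_0\}\big)\le c\,l\epsilon\,m(B_n(x,2\delta)), \]
with $c$ independent of $x$, $n$ and $\epsilon$. The same bound holds for
$B_n(x,\delta)\cap\{|C|\circ a^n>R_0\}$, using the $cu$-plaques meeting
$a^nB_n(x,\delta)$ and the invariance of $m$. By (P3) we can fix $\epsilon$,
independently of $x$ and $n$, so that these two sets do not cover
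$B_n(x,\delta)$ up to a null set. Hence there is $y'\in B_n(x,\delta)$ with
$|C|\le R_0$ at both $y'$ and $a^ny'$. Let $y=zy'$, with $z$ given by (P3). Then
$|C|$ is uniformly bounded at $y$ and $a^ny$, and \eqref{frameeqn} gives the
result.
\end{proof}

\begin{prop}\label{growthprop}
As $n\to\infty$, $\frac1n\log\|\cA(a^n,x)\|\to\Lambda$ uniformly in $x\in M$.
\end{prop}
\begin{proof}
Let $\Lambda'=\lim\frac1n\log\max_x\|\cA(a^n,x)\|$, so that
$\Lambda'\ge\Lambda$. For $\epsilon>0$ we have
$\|\cA(a^k,\cdot)\|\le c_\epsilon e^{(\Lambda'+\epsilon)k}$ for all $k\ge0$. Here
and below $c_\epsilon$ denotes constants depending only on $\epsilon$.

Given $x$, $n$ and $L$, apply Lemma \ref{shadowlem} to the orbit segment of
length $n+2L$ starting at $a^{-L}x$. Let $y$ be the resulting point, and let
$y'=a^Ly$. Then $d(a^kx,a^ky')\le Re^{-\gamma L}$ for $0\le k\le n$. Let
$\gamma'$ be $\gamma$ times the H\"older exponent of $\cA(a,\cdot)$. Replacing the
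factors of the product one at a time gives
\begin{equation}\label{teleeqn}
\|\cA(a^n,x)-\cA(a^n,y')\|\le c_\epsilon\,n\,e^{(\Lambda'+\epsilon)n-\gamma'L}.
\end{equation}

By subadditivity we can choose $x$ with $\|\cA(a^n,x)\|\ge e^{\Lambda'n}$. Take
$L=\lceil2\epsilon n/\gamma'\rceil$. For large $n$, \eqref{teleeqn} gives
$\|\cA(a^n,y')\|\ge\frac12e^{\Lambda'n}$. On the other hand,
\[ \|\cA(a^n,y')\|\le\big(\max\|\cA(a^{-1},\cdot)\|\big)^{2L}\,
Re^{\Lambda(n+2L)}. \]
So $\Lambda'\le\Lambda+O(\epsilon)$, and therefore $\Lambda'=\Lambda$.

Now suppose that for some $\beta\in(0,\gamma')$ there are arbitrarily large $n$,
and points $x$ depending on $n$, with $\|\cA(a^n,x)\|\le e^{(\Lambda-\beta)n}$.
Take $L=n$. Then \eqref{teleeqn} gives
$\|\cA(a^n,y')\|\le c_\epsilon ne^{(\Lambda+\epsilon-\beta)n}$. Using the uniform
upper bound on the first and last thirds of the orbit of $y$, we get
\[ R^{-1}e^{3\Lambda n}\le\|\cA(a^{3n},y)\|\le
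c_\epsilon\,n\,e^{(3\Lambda+3\epsilon-\beta)n}. \]
For $\epsilon<\beta/3$ this is impossible.
\end{proof}

When $\pi$ is trivial, Proposition \ref{growthprop} supplies the bunching needed
for the classical argument of Liv\v sic; compare \cite{gs1,ks1}.

\begin{lem}\label{livlem}
If $\pi$ is trivial, every measurable invariant section $\phi$ of $\cE$ agrees
almost everywhere with a H\"older section.
\end{lem}
\begin{proof}
We may assume that $\phi$ is strictly invariant on an invariant conull set.
Proposition \ref{growthprop} for $a$ and $a^{-1}$ gives
$\|\cA(a^n,\cdot)\|\le c_\epsilon e^{\epsilon|n|}$ for every $\epsilon>0$. For
$y\in W^s_{loc}(x)$ put $\mathcal H_n=\cA(a^{-n},a^ny)\cA(a^n,x)$. Then
\[ \mathcal H_{n+1}-\mathcal H_n=\cA(a^{-n},a^ny)
\big[\cA(a^{-1},a^{n+1}y)\cA(a,a^nx)-\Pi_{a^nx}\big]\cA(a^n,x). \]
The bracket is $O(e^{-\gamma'n}d(x,y)^\theta)$ for some $\gamma',\theta>0$. Hence
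$\mathcal H_n$ converges to a limit $\mathcal H$ with
$\|\mathcal H-\Pi_x\|\le c\,d(x,y)^\theta$.

Take a compact set of measure greater than $1/2$ on which $\phi$ is continuous
and $|C|$ is bounded. If $x$ and $y$ are generic for this set, then $a^nx$ and
$a^ny$ both lie in it for infinitely many $n$. Along these times
$\|\cA(a^{-n},a^ny)\|\le|C|(y)\,|C|(a^ny)$ is bounded, and so
\[ \phi(y)-\mathcal H_n\phi(x)
=\cA(a^{-n},a^ny)\big(\phi(a^ny)-\phi(a^nx)\big)\to0. \]
Therefore
\begin{equation}\label{holdeqn}
\|\phi(y)-\phi(x)\|\le c\,d(x,y)^\theta\|\phi(x)\|.
\end{equation}
The same estimate holds for generic points on a local unstable leaf and, by
invariance, along local $Z$ orbits. By (P1), almost every pair of nearby points
$x,y$ is joined by three such steps, with generic endpoints and lengths
$O(d(x,y))$. So \eqref{holdeqn} holds for almost every nearby pair. Fixing a
typical $x$ shows that $\phi$ is locally essentially bounded, and the lemma
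follows.
\end{proof}

We can now finish the proof. Let $e^{\ell_1}\ge\dots\ge e^{\ell_d}$ be the
eigenvalues of $\pi(a)$. Proposition \ref{growthprop}, applied to the exterior
powers of $\cE$, shows that the $i$th singular value of $a^n:\cE_x\to\cE_{a^nx}$
is $e^{n\ell_i+o(n)}$, uniformly in $x$. By Bochi and Gourmelon
\cite[Theorem A]{bg}, a uniform exponential gap between the $i$th and $(i+1)$st
singular values implies a dominated splitting of index $i$. Dominated splittings
of H\"older cocycles over diffeomorphisms are H\"older \cite{hps}, and they agree
almost everywhere with the corresponding Oseledets splittings. We obtain a
H\"older splitting $\cE=\bigoplus\cE^\ell$ such that, for almost every $x$, the
space $\cE^\ell_x$ is the image under $C(x)$ of the $e^\ell$-eigenspace of
$\pi(a)$.

For $X\in\mathfrak g$ put $\rho_x(X)=C(x)\,d\pi(X)\,C(x)^{-1}$. By
\eqref{frameeqn},
\[ \rho_{gx}(\Ad(g)X)=g\,\rho_x(X)\,g^{-1}. \]
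The operator $\rho_x(\log a)$ is multiplication by $\ell$ on $\cE^\ell_x$, so it
agrees almost everywhere with a H\"older function of $x$. The conjugates of
$\log a$ span $\mathfrak g$. Hence $\rho$ has a H\"older representative. By
continuity $\rho_x$ integrates, for every $x$, to a representation $\pi_x$ of $G$
on $\cE_x$, and $\pi_x(g)$ is locally H\"older in $(g,x)$.

Define $g\star e=g\,\pi_x(g)^{-1}e$ for $e\in\cE_x$. Almost everywhere we have
$g\star C(x)=C(gx)k(g,x)$. So $\star$ is a second H\"older action of $G$ on $\cE$,
and it is framed with trivial representation. The measurable inner product $F_x$
for which $C(x)$ is an isometry is $\star$-invariant, and so is its dual. By Lemma
\ref{livlem} both have H\"older representatives. These are inverse to each other
everywhere, so $F_x$ is positive definite for every $x$.

Let $K'\supset K$ be the group of all orthogonal maps commuting with $\pi(G)$. It
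is the stabilizer in $GL(V)$ of the pair formed by $d\pi$ and the inner product.
The orbit of this pair is a closed submanifold, because $GL(V)$ acts properly on
inner products. Hence the isometries $V\to(\cE_x,F_x)$ which intertwine $d\pi$
with $\rho_x$ form a H\"older principal $K'$-bundle $P'$ over all of $M$. Almost
everywhere $P'_x=C(x)K'$, and $G$ acts on $P'$ by $p\mapsto gp\,\pi(g)^{-1}$.

Finally, $s$ is a measurable invariant section of $P'/K$. Embed $K'/K$ as an
orbit in an orthogonal representation of $K'$. The associated vector bundle is
framed with trivial representation, so Lemma \ref{livlem} shows that $s$ has a
H\"older representative. This representative takes its values in $P'/K$ and in
$P/K$, since both conditions are closed and hold almost everywhere. It satisfies
\eqref{simpleeqn} everywhere by continuity. \qed

\subsection{Proof of Corollaries \ref{livcor} and \ref{classcor}}
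Let $\phi$ be a measurable invariant section of a H\"older $G$-vector bundle.
Frame the bundle as above and put $v(x)=C(x)^{-1}\phi(x)$. By \eqref{frameeqn},
$\|\pi(g)v(x)\|=\|v(gx)\|$. Let $b$ be a conjugate of $a$. By Poincar\'e
recurrence, for almost every $x$ the sequence $\pi(b^n)v(x)$ has bounded
subsequences as $n\to\infty$ and as $n\to-\infty$. So $d\pi(\log b)v(x)=0$. Since
finitely many such $\log b$ span $\mathfrak g$, the vector $v(x)$ is fixed by
$\pi(G)$. Thus $\phi$ is $\star$-invariant, and Lemma \ref{livlem} applies. A
conjugacy between two cocycles, and also its inverse, is an invariant section of
a bundle of homomorphisms. This proves Corollary \ref{livcor}.

In Corollary \ref{classcor}, (1) and (2) are equivalent by Theorem \ref{volthm},
and they imply (3) by Theorem \ref{mainthm}. Each of (3) and (4) gives an
invariant probability measure of full support, and so implies (1). In case (3)
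the measure comes from the frames, since $\pi(G)K$ preserves Lebesgue measure on
$V$. In case (4) it comes from Haar measure.

Assume (1)--(3). Transporting the inner product and the weight spaces of $V$ by
the section $s$ gives the metric and the splitting $\bigoplus E_\chi$. The zero
weight bundle is $E^c$, because $E^c$ consists exactly of the vectors whose
orbits under $A$ are bounded. So every $b\in A$ outside the kernels of the
nonzero weights is partially hyperbolic with center $E^c$. In the terminology of
\cite{dsvx}, the action is \emph{totally Anosov}. The classification in
\cite[Section 2]{dsvx} states that a $C^\infty$ volume preserving totally Anosov
action of a semisimple group, all of whose simple factors have real rank at least
two, is up to a finite cover $C^\infty$ conjugate to a bi-homogeneous action. This
gives (4). \qed

\subsection{Proof of Theorem \ref{exthm}}
Inducing from a parabolic subgroup is the standard way to obtain actions without
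invariant measures; see \cite{nz}. We make the induced action Anosov by choosing
the normal bundle to be a Galois conjugate of the unipotent radical.

Let $F$ be a real quadratic field, $\mathcal D$ a central division algebra of
degree $3$ over $F$, and $\mathcal O\subset\mathcal D$ an order containing the
integers of $F$. Since the degree is odd,
$\mathcal D\otimes_{\mathbb Q}\R=V_1\oplus V_2$, where each $V_i$ is the algebra
of real $3\times3$ matrices. The group $\mathcal O^1$ of elements of reduced norm
one is a cocompact lattice in $SL(3,\R)\times SL(3,\R)$ \cite{morris}.

For $i=1,2$, let $L_i=SL(3,\R)\times SL(3,\R)$ act on $V_i$ by
$(g,h)X=gXh^{-1}$, and trivially on the other summand. Let $r\in\R$ act by
$e^{-r}$ on $V_1$ and by $e^r$ on $V_2$. Put
\[ S=(L_1\times L_2\times\R)\ltimes(V_1\oplus V_2). \]
A totally positive unit of $F$ other than $1$ has conjugates $e^{-r_0}$ and
$e^{r_0}$ with $r_0\neq0$, and multiplication by it preserves $\mathcal O$. The two
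real places of $F$ embed $\mathcal O^1\times\mathcal O^1$ in $L_1\times L_2$. Thus
\[ \Delta=(\mathcal O^1\times\mathcal O^1\times r_0\mathbb Z)\ltimes\mathcal O \]
is a cocompact lattice in $S$.

The subgroup $Q_2=(L_2\times\R)\ltimes V_2$ of $S$ is isomorphic to the group of
matrices
\[ \begin{pmatrix}e^{r/2}g&*\\0&e^{-r/2}h\end{pmatrix},\qquad g,h\in SL(3,\R). \]
This is the stabilizer in $SL(6,\R)$ of an oriented $3$-plane. So
$Q=L_1\times Q_2$ is a subgroup both of $S$ and of $G=L_1\times SL(6,\R)$, and
$S=Q\ltimes V_1$. Define
\[ M=G\times_Q(S/\Delta). \]
This is a closed connected manifold. The group $G$ acts locally freely on $M$,
because $Q$ acts locally freely on $S/\Delta$. There is an equivariant map from
$M$ onto $G/Q$, the Grassmannian of oriented $3$-planes in $\R^6$. The
Grassmannian has no $SL(6,\R)$-invariant probability measure, so $M$ has no
$G$-invariant one.

The $V_1$ orbits in $S/\Delta$ are permuted by $Q$. They define a $G$-invariant
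subbundle of $TM$ complementary to the $G$ orbits. Since $Q_2$ acts on $V_1$ by
scalars, this subbundle is $V_1\otimes\mathcal L$, where $\mathcal L$ is a line
bundle pulled back from $G/Q$. The factor $L_1$ acts linearly on $V_1$, and
preserves any metric on $\mathcal L$ pulled back from $G/Q$. The element
\[ \big(\operatorname{diag}(4,1,\tfrac14),\
\operatorname{diag}(8,2,\tfrac1{16})\big)\in L_1 \]
has no eigenvalue of modulus one on $V_1$. It is therefore normally hyperbolic to
the orbit foliation, and the action is Anosov, also in the sense of \cite{gs1}.
Condition (2) of Corollary \ref{classcor} fails, and hence so do the others. \qed

\end{document}
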